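\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.} }{\hfill$\diamondsuit$\medskip}
\def\RR{\mathbb R}
\def\LL{\mathcal L}
\def\EE{\mathcal E}
\def\JJ{\mathcal J}
\def\nut{\mathsf{Nut}}
\def\bolt{\mathsf{Bolt}}
\def\sch{\mathsf{Sch}}

\begin{document}

\title{Dilute Gravitational Instantons, Force Balance,\\ and Toric Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

When Gibbons and Hawking \cite{GH} set out to organize the gravitational instantons known in 1979, they did so by means of the fixed points of a Killing field. Symmetry has remained the main tool for studying those complete Ricci-flat $4$-manifolds that are not locally hyper-K\"ahler. The Riemannian Kerr and Taub-bolt metrics are {\em toric}, in the sense that a $2$-torus acts on them effectively by isometries. So are the metrics with which Chen and Teo \cite{CT} disproved the Riemannian version of black-hole uniqueness. It is a basic problem to decide whether the Einstein equations force such symmetry.

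For the metrics just mentioned, complex geometry provides an answer. They are all Hermitian. Biquard and Gauduchon \cite{BG} classified the toric Hermitian ALF instantons, and Li \cite{Li} showed that in the Hermitian non-K\"ahler case the torus action is automatic. Biquard, Gauduchon and LeBrun \cite{BGL} used Wu's open condition $\det(W^+)>0$ to prove that every Ricci-flat metric near one of these is again Hermitian. Andersson and Araneda \cite{AA} then obtained the infinitesimal version of this result.

However, the Hermitian examples have turned out to be exceptional. Li and Sun \cite{LS} constructed asymptotically flat toric instantons of arbitrarily large Euler characteristic, and these cannot be Hermitian once $\chi\geq4$. The first new family was written down by Teo \cite{Teo}, and Andersson, Dahl and Nilsson \cite{ADN1,ADN2} have since given a closed formula for simply connected toric instantons in general. All of this work assumes the torus action from the outset. Wu's criterion cannot remove that assumption, because its conclusion is false for these metrics.

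In this article we derive the torus action from the Einstein equations in a regime that contains instantons of arbitrarily complicated topology. An instanton will be called {\sf asymptotically flat} (AF), with {\sf twist} $\beta$, if it approaches at the rate $O(r^{-1})$ the quotient of $\RR^3\times\RR$ by the screw motion with translation $8\pi$ and rotation angle $8\pi\beta$. We consider AF instantons that are built from several widely separated copies of the following {\sf elementary instantons}, listed with their masses $m$ and NUT charges $n$:
\[
\begin{array}{l|c|c|c}
 &\text{Taub-NUT }(\nut^\pm)&\text{Schwarzschild }(\sch)&\text{Taub-bolt }(\bolt^\pm)\\ \hline
(m,n)&(1,\pm1)&(1,0)&(5/4,\pm1)
\end{array}
\]
Roughly, a sequence of AF instantons is {\sf dilute} if these constituents lie at mutual distances comparable to $d\to\infty$, the twist is $O(d^{-2})$, and the usual ALF fall-off holds uniformly in the distance to the nearest constituent. The precise conditions are in Definition \ref{dilute}. They involve no Killing field and no sign condition on the curvature, and the constituents may be placed in any configuration in $\RR^3$.

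Call an ordered list of $\ell\geq2$ elementary instantons an {\sf admissible chain} if
\[
n_1+\dots+n_l>0\quad\text{for } 1\leq l<\ell,\qquad n_1+\dots+n_\ell=0,
\]
and no two neighbors are Taub-NUT spaces of the same sign.

\begin{main}
Let $(M_j,h_j)$ be a dilute sequence of AF gravitational instantons. Then, for all large $j$, the metric $h_j$ is toric and infinitesimally rigid, and its twist is non-zero. Moreover, the rescaled positions of the constituents converge to points of a line parallel to the axis of the twist, along which the constituents form an admissible chain.
\end{main}

Here {\sf infinitesimally rigid} means that every solution of the linearized Ricci-flat equation with ALF fall-off is a Lie derivative of the metric. The proof is completed in \S\ref{rigid}. In particular, no counterexample to the conjectured uniqueness of Schwarzschild among non-flat instantons asymptotic to $\RR^3\times S^1$ can be produced by a dilute superposition of these spaces.

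The restrictions in Theorem A are sharp, and this gives a counterpart of the local theorem of \cite{BGL} on infinitely many manifolds.

\begin{main}
For every admissible chain and every sufficiently small $\beta>0$, there is a simply connected toric AF instanton $(M,h_\beta)$ of twist $\beta$. As $\beta\to0$, these instantons are dilute, with the given chain as constituents. Each $h_\beta$ is infinitesimally rigid, and every Ricci-flat metric sufficiently $C^3_1$-close to $h_\beta$ is toric. If $\chi(M)\geq4$, then $h_\beta$ is Hermitian for neither orientation.
\end{main}

This is proved in \S\ref{exist}. As in \cite{BGL}, the $C^3_1$ norm of a tensor $\psi$ is $\sup\sum_{i\leq3}(1+\mathrm{dist})^{1+i}|\nabla^i\psi|$. The number of admissible chains grows exponentially with $\ell$. The chains $(\nut^+,\sch,\nut^-)$ and $(\bolt^+,\bolt^-)$ have $\chi=4$, so by \cite[Theorem A]{ADN2} they yield members of the first non-Hermitian Li-Sun family.

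Several of the ideas used here have a history. Li and Sun \cite{LS} observed that their metrics split into elementary instantons as the twist degenerates. The existence problem for more general toric AF metrics has been studied by Aksteiner, as reported in \cite{ADN1}. Accordingly, the point of Theorem B is its rigidity assertion, and the construction is included to obtain the required uniform estimates. The view of Kerr as a monopole and an anti-monopole held apart by a magnetic field comes from \cite{GP,DGGH}. We compute forces by the surface integrals of Einstein, Infeld and Hoffmann \cite{EIH}, and we solve the Einstein equation modulo obstructions as in \cite{Biq,Oz}.

Our results concern only the dilute regime. They do not decide whether every AF instanton is toric, or whether the Li-Sun metrics are rigid for all values of the twist.

\section{The Equations of Motion, Revisited}

Consider a circle bundle over a domain in $\RR^3$, whose generator $K$ has period $8\pi$. Any invariant metric on it can be written as
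\[
h=V\theta^2+V^{-1}\gamma ,
\]
where $\theta$ is a connection form and $\gamma$ is a metric on the base. Set $U=\frac12\log V$ and $b=\frac12\star_\gamma d\theta$. Write $G$ for the Einstein tensor, $\Delta$ for $\tr\nabla^2$, and $\delta$ for the Euclidean metric. For a $1$-form $\alpha$, let $T(\alpha)=\alpha\otimes\alpha-\frac12|\alpha|^2\gamma$. The equation $\Ric(h)=0$ then takes the standard form \cite{GH}
\begin{equation}\label{kk}
\Delta_\gamma U=2V^2|b|^2,\qquad d(V^2b)=0,\qquad G(\gamma)=2T(dU)-2V^2T(b).
\end{equation}
For an arbitrary invariant metric with $U$ bounded, the errors in these three equations are together comparable to $\Ric(h)$. The error in the third is exactly the horizontal part of $G(h)$.

The elementary instantons $(N,g)$ are given, for $r\geq\sqrt{m^2-n^2}$, by
\begin{equation}\label{elem}
V=\frac{r^2-m^2+n^2}{(r+m)^2-n^2},\quad \gamma=dr^2+(r^2-m^2+n^2)g_{S^2},\quad d\theta=\Omega:=2n\,\mathrm{vol}_{S^2}.
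\end{equation}
We regard $r$ as $|y|$ for $y\in\RR^3$. Thus $U=-m/r+O(r^{-2})$ and $\gamma=\delta+O(r^{-2})$. The coordinates $y_1,y_2,y_3$ are smooth harmonic functions on all of $N$.

The forces between instantons come from the following property of the $3$-dimensional Einstein tensor. By the {\sf flux} of a symmetric tensor $S$ through a Euclidean sphere we mean the vector $\oint S(\cdot,\nu)$.

\begin{lem}\label{flux}
Suppose that $\|\gamma-\delta\|_{C^2}\leq\epsilon\ll1$ on a fixed spherical shell. Then the flux of $G(\gamma)$ through a concentric sphere is $O(\epsilon^2)$, and the flux of $DG_\gamma(\dot\gamma)$ is $O(\epsilon\|\dot\gamma\|_{C^2})$.
\end{lem}

\begin{proof}
Up to sign, $DG_\delta(q)_{ij}=\frac12\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_mq_{ln}$. Each row of this matrix is a curl, and so has zero flux through any closed surface. The remaining terms have the stated sizes.
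\end{proof}

Now fix $\ell\geq2$ elementary instantons with $\sum n_a=0$, and a number $B\geq0$. Given distinct points $x_a\in\RR^3$, with third coordinates $z_a$, set
\begin{equation}\label{uv}
u=-\sum_a\frac{m_a}{|x-x_a|},\qquad v=-\sum_a\frac{n_a}{|x-x_a|}-Bz,
\end{equation}
where $z$ is the third coordinate of $x$. Let $\mathcal T=T(du)-T(dv)$, computed with respect to $\delta$, and define
\[
\EE=\sum_{a<b}\frac{w_{ab}}{|x_a-x_b|}-B\sum_an_az_a,\qquad w_{ab}=m_am_b-n_an_b .
\]

\begin{lem}\label{force}
The flux of $\mathcal T$ through a small sphere about $x_a$ is $-4\pi\nabla_{x_a}\EE$.
\end{lem}

\begin{proof}
Since $\dv T(du)=(\Delta u)du$, the flux is independent of the radius. Let $u_a$ and $v_a$ be the parts of $u$ and $v$ that are regular at $x_a$. The terms quadratic in the singular parts contribute nothing, by symmetry. As the sphere shrinks, the cross terms give $4\pi(m_a\nabla u_a-n_a\nabla v_a)(x_a)=-4\pi\nabla_{x_a}\EE$.
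\end{proof}

\begin{prop}\label{equil}
At any critical point of $\EE$, one has $B>0$, the points $x_a$ lie on a vertical line, and the constituents, ordered by height, form an admissible chain. The null space of the Hessian consists of the simultaneous translations of all the points. Conversely, if $B>0$, each admissible chain gives exactly one critical point, up to translation.
\end{prop}

\begin{proof}
By inspection, $w_{ab}\geq0$, with equality only for two Taub-NUT spaces of the same sign. Join $a$ to $b$ when $w_{ab}>0$. The resulting graph is connected, because two Taub-NUT spaces of the same sign are both joined to a constituent of the opposite charge.

Let $x^\perp$ be the horizontal part of $x$. At a critical point,
\[
0=\sum_ax_a^\perp\cdot\nabla_{x_a}\EE=-\sum_{a<b}w_{ab}\frac{|x_a^\perp-x_b^\perp|^2}{|x_a-x_b|^3},
\]
so the points lie on a vertical line. Order them by height. Summing the equations $\partial\EE/\partial z_a=0$ over $a\leq l$ gives
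\[
B(n_1+\dots+n_l)=\sum_{a\leq l<b}\frac{w_{ab}}{(z_b-z_a)^2}>0\qquad(l<\ell).
\]
If constituents $a$ and $a+1$ were Taub-NUT spaces of the same sign, then $z_a$ and $z_{a+1}$ would both be critical points of $z\mapsto\sum_{b\neq a,a+1}w_{ab}|z-z_b|^{-1}-Bn_az$. This is impossible, since this function is strictly convex on $[z_a,z_{a+1}]$. The chain is therefore admissible.

At a vertical configuration, the Hessian of $\EE$ on a displacement $(s_a)$ is
\[
\sum_{a<b}\frac{w_{ab}}{|z_a-z_b|^3}\Big(2(s_a-s_b)_3^2-|s_a^\perp-s_b^\perp|^2\Big).
\]
It is the direct sum of two semi-definite forms, and connectedness of the graph identifies its null space.

Finally, for an admissible chain, the restriction of $\EE$ to vertical configurations is a convex function of the gaps $t_l=z_{l+1}-z_l>0$. It is a sum of non-negative convex terms that include $w_{l,l+1}/t_l$ and $B(n_1+\dots+n_l)t_l$ for each $l$, with positive coefficients. It is thus strictly convex and proper, and has exactly one critical point.
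\end{proof}

\section{Dilute Gravitational Instantons}

Let $(N_a,g_a)$, $1\leq a\leq\ell$, be elementary instantons, with $\ell\geq2$ and $\sum n_a=0$. Fix $c>0$, and choose points $x_a$ such that the balls $B(x_a,5c)$ are disjoint and contained in the unit ball. For large $d$, set
\[
p_a=dx_a,\qquad r_a=|y-p_a|,\qquad \sigma=\min_ar_a .
\]
Let $\Omega_a$ be the form $\Omega$ of \eqref{elem} for $N_a$, centered at $p_a$. Choose a closed $2$-form $\Omega_0$ on $\RR^3-\{p_a\}$ that equals $\Omega_a$ for $r_a\leq4cd$, vanishes for $|y|\geq2d$, and has $i$-th derivatives $O(d^{-2-i})$ elsewhere. It is the curvature of a connection $\theta_0$ on a circle bundle. Attaching the cores $\{r\leq2\}\subset N_a$ to the part of this bundle over $\{\sigma\geq2\}$ gives a simply connected manifold $M$ with $\chi(M)=\sum\chi(N_a)$. We set $\sigma=2$ on the cores.

Let $\xi=y_1\partial_2-y_2\partial_1$. For $\beta\geq0$, our reference metric outside the cores is
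\[
g_0=\theta_0^2+\sum_{i=1}^3(dy_i-\beta\xi^i\theta_0)^2 .
\]
For $|y|\geq2d$, write $\theta_0=dt$, and let $y'$ be the result of rotating $y$ through the angle $-\beta t$ about the third axis. Then $g_0=dt^2+|dy'|^2$ is the flat model of twist $\beta$. We call $(t,y')$ the {\sf flat coordinates} on the universal cover of this region.

\begin{defn}\label{dilute}
Consider a sequence of such data, with fixed constituents and fixed $c$, for which $d\to\infty$, the points $x_a$ converge, and $\beta d^2\to B\in[0,\infty)$. A sequence of Ricci-flat metrics $h_j$ on the resulting manifolds $M_j$ is {\sf dilute} if
\begin{itemize}
\item[(i)] outside the cores, $|\nabla^i(h_j-g_0)|\leq C_i\sigma^{-1-i}$ with respect to $g_0$ for every $i\geq0$, where $C_i$ is independent of $j$; and
\item[(ii)] $h_j\to g_a$ smoothly on compact subsets of each $N_a$.
\end{itemize}
\end{defn}

The constants $C_i$ need not be small. We will usually suppress $j$. Implied constants are independent of $j$, and an estimate by a power of $\sigma$ is understood to gain a factor $\sigma^{-1}$ with each derivative. Elliptic estimates are applied on balls of radius comparable to $\sigma$, after unwrapping the circle. Note that the curvature of $h$ is $O(\sigma^{-3})$.

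On any region $|y|\leq Rd$, with $R$ fixed, we use the frame formed by $K$, which carries the index $0$, and the $\theta_0$-horizontal lifts of the $\partial_i$. Since $\beta=O(d^{-2})$, we have $h=\theta_0^2+\delta+O(\sigma^{-1})$ there. A bar will denote the average over the circle. The circles have bounded length, so a function differs from its average by at most a constant times the supremum along the circle of any of its iterated $K$-derivatives. Thus $h-\bar h$ and $\Ric(\bar h)$ are $O(\sigma^{-i})$ for every $i$. In particular, $\bar h$ satisfies \eqref{kk} up to errors that will be negligible in what follows.

\begin{prop}\label{balance}
The limiting configuration of any dilute sequence is a critical point of $\EE$.
\end{prop}

\begin{proof}
Let $U,\theta,b,\gamma$ be the data of $\bar h$. We first show that, in the variable $x=y/d$,
\begin{equation}\label{first}
d\cdot U\longrightarrow u,\qquad d\cdot b\longrightarrow dv
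\end{equation}
smoothly on compact subsets of $\RR^3-\{x_a\}$. Subsequential limits exist by (i). By \eqref{kk}, the first limit is harmonic, and the second is closed and co-closed.

By (i), the first limit decays at infinity and is $O(|x-x_a|^{-1})$ near $x_a$. To find its pole, observe that \eqref{kk} gives $\Delta_\delta U=O(r_a^{-4})$ for $r_a\leq4cd$. The fluxes of $\nabla U$ through the spheres $r_a=r$ and $r_a=cd$ therefore differ by $O(1/r)$. For fixed $r$, the former converges to $4\pi m_a+O(1/r)$, by (ii). Letting $r\to\infty$ shows that the limit is $u$.

Next, $\theta=\theta_0-\beta(y_1dy_2-y_2dy_1)+O(\sigma^{-1})$, up to terms that are $O(d^{-2})$ on each region $|y|\leq Rd$. So the second limit tends to $-B\,dz$ at infinity, and is $O(|x-x_a|^{-2})$ near $x_a$. Its flux there is $\frac12\int_{S^2}d\theta=4\pi n_a$. It is therefore $dv$.

Now work on a fixed shell about $x_a$, with the rescaled metric $\hat\gamma=d^{-2}\gamma=\delta+q$, where $q=O(d^{-1})$. By \eqref{kk} and \eqref{first},
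\begin{equation}\label{stress}
G(\hat\gamma)=2d^{-2}\mathcal T+o(d^{-2}).
\end{equation}
In dimension three, $G$ determines the whole curvature tensor, so the linearized curvature of $q$ is $O(d^{-2})$. Thus the $1$-forms $(\partial_iq_{jl}-\partial_jq_{il})dx^l$ are closed up to $O(d^{-2})$. As the shell is simply connected, they equal $d\omega_{ij}+O(d^{-2})$, with $\omega$ skew and $O(d^{-1})$. The forms $(q_{lj}+\omega_{lj})dx^l$ are in turn closed up to $O(d^{-2})$, and so equal $2d\eta_j+O(d^{-2})$. Hence $q=\LL_\eta\delta+O(d^{-2})$, with $\eta=O(d^{-1})$. In the coordinates $x+\eta$ we therefore have
\begin{equation}\label{good}
\hat\gamma=\delta+O(d^{-2}),
\end{equation}
while \eqref{stress} remains valid. By Lemma \ref{flux}, the flux of $G(\hat\gamma)$ is $O(d^{-4})$. The flux of $\mathcal T$ thus vanishes, and Lemma \ref{force} gives the result.
\end{proof}

In particular $B>0$, so that $\beta$ is comparable to $d^{-2}$.

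\section{Rigidity Results}\label{rigid}

Proposition \ref{balance} gives axial symmetry only in the limit. To obtain exact Killing fields, we study the linearized Einstein equation. Let $P=\nabla^*\nabla-2\mathring R$ be the Einstein operator on symmetric $2$-tensors, and let $\mathcal Bk=-\dv k+\frac12d\tr k$. For a Ricci-flat metric $h$,
\begin{equation}\label{ident}
2\,D\!\Ric(k)=Pk-\LL_{\mathcal Bk}h,\quad \mathcal B\LL_Yh=\nabla^*\nabla Y,\quad P\LL_Yh=\LL_{\nabla^*\nabla Y}h .
\end{equation}
Fix $\tau=2/3$, and set
\[
\JJ(h)=\{k\ :\ Pk=0,\ |k|=O(\sigma^{-\tau})\}.
\]
The trace and divergence of any $k\in\JJ(h)$ decay and are annihilated by $\nabla^*\nabla$, so they vanish by the maximum principle. In particular, $D\!\Ric(k)=0$. Our goal is to show that $\dim\JJ(h_j)\leq1$.

We write $C^{i,\alpha}_\nu$ for the scale-invariant H\"older space of tensors of size $O(\sigma^{-\nu})$.

\begin{lem}\label{barrier}
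For any sequence of metrics satisfying (i) and (ii), Ricci-flat or not, there are constants $C$ and $R_1$ such that, for large $j$ and all $\psi\in C^{2,\alpha}_\tau$,
\[
\|\psi\|_{C^{2,\alpha}_\tau}\leq C\Big(\|P\psi\|_{C^{0,\alpha}_{\tau+2}}+\sup_{\sigma\leq R_1}|\psi|\Big).
\]
Moreover, on tensors of any type, $\nabla^*\nabla:C^{2,\alpha}_\tau\to C^{0,\alpha}_{\tau+2}$ has a uniformly bounded inverse.
\end{lem}

\begin{proof}
Let $\zeta$ be a cut-off function equal to $1$ on the unit ball and supported in the ball of radius $2$. For a large fixed $R$, set
\[
f=\sum_a\big|y-\zeta(y/Rd)\,p_a\big|^{-\tau}.
\]
This is comparable to $\sigma^{-\tau}$, and is radial for $|y|\geq2Rd$. Since $\Delta_\delta r^{-\tau}=-\tau(1-\tau)r^{-2-\tau}$, condition (i) gives $\Delta f\leq-c'\sigma^{-2-\tau}$ for large $\sigma$, with $c'>0$. Put $S=\sup\sigma^\tau|\psi|$. For $\sigma\geq R_1$, Kato's inequality gives
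\[
\Delta|\psi|\geq-\big(\|P\psi\|_{C^{0,\alpha}_{\tau+2}}+CS/R_1\big)\sigma^{-2-\tau}.
\]
Compare $|\psi|$ with a multiple of $f$, and take $R_1$ large enough to absorb the term in $S$. Schauder estimates then give the first claim.

The same estimate holds for $\nabla^*\nabla$, and its $C^0$ part holds for Dirichlet problems on an exhaustion. For this operator the last term can be dropped. Otherwise a normalized limit would be a non-zero decaying solution of $\nabla^*\nabla\psi=0$, on some $M_j$ or some $N_a$, contrary to the maximum principle. Exhaustion now gives the inverse.
\end{proof}

The next two lemmas express the fact that a trace-free, divergence-free tensor cannot have a $1/r$ term.

\begin{lem}\label{liouville}
Let $k$ be a harmonic, trace-free, divergence-free symmetric tensor on the complement in Euclidean $\RR^4$ of finitely many lines parallel to the $t$-axis. If $|k|\leq C(r^{-3/2}+r^{-\tau})$, where $r$ is the distance to these lines, then $k=0$.
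\end{lem}

\begin{proof}
The integral of $|k|$ over a tube of radius $\epsilon$ and unit length is $O(\epsilon^{3/2})$. A cut-off argument therefore shows that $\dv k=0$ as a distribution on $\RR^4$, and that $\Delta k$ annihilates test functions which vanish on the lines. Near each line, then, $\Delta k=\mu(t)\otimes\delta_0$, where $\mu$ is a matrix of distributions and $\delta_0$ is the transverse Dirac mass. The equation $\dv\Delta k=0$ kills every entry of $\mu$ except $\mu_{00}$, and the trace kills this one. So $k$ is harmonic on $\RR^4$. It is bounded by the mean value property, hence constant, hence zero.
\end{proof}

A {\sf dipole} will mean a matrix whose entries are linear combinations of the functions $\partial_i(1/r)$.

\begin{lem}\label{neck}
Let $h$ be either $g_a$ or a member of a dilute sequence, considered on $\{2\leq r\leq4R\}\subset N_a$, with $R\leq cd$ in the second case. Let $k$ be trace-free and divergence-free, with $Pk=0$ and $|k|\leq r^{-\tau}$. Suppose that $|k|\leq\epsilon$ for $r\geq R$. Then there are a constant matrix $\mu$ and a dipole $\Pi$ with bounded coefficients such that, for all $3\leq r\leq2R$,
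\[
k=\frac\mu r+\Pi+O(r^{-2-\tau}+\epsilon),\qquad |\mu|\leq C(r^{-1}+\epsilon r).
\]
In particular, $|k|\leq C(r^{-2}+\epsilon)$.
\end{lem}

\begin{proof}
Suppose that $|k|\leq CE$, where $E=r^{-p}+\epsilon$ and $p\in\{\tau,1+\tau\}$. Interior estimates and averaging give
\[
\Delta_\delta\bar k=O(r^{-3}E),\quad \dv_\delta\bar k=O(r^{-2}E),\quad \tr_\delta\bar k=O(r^{-1}E),\quad k-\bar k=O(r^{-1}E),
\]
where the Euclidean operators act on the matrix of components. Since $p$ is not an integer, the first equation has a particular solution of size $O(r^{-1-p}+\epsilon)$.

Subtract this from $\bar k$, and split the harmonic remainder by Green's formula into the contributions of an outer and an inner sphere. The sphere $r=3R$ contributes $O(R^{-1-p}+\epsilon)$. The inner sphere contributes $\mu/r+\Pi+O(r^{-3})$, with bounded coefficients.

The trace and divergence of $\mu/r$ on any one sphere determine $\mu$. The second and third equations therefore give
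\[
|\mu|/r\leq C(r^{-1-p}+r^{-2}+\epsilon)
\]
at every radius. Thus the case $p=\tau$ yields the hypothesis for $p=1+\tau$, and that case yields the lemma.
\end{proof}

For $s\in\RR^3$, the function $s\cdot y$ is harmonic on $N_a$, so $\LL_{\nabla(s\cdot y)}g_a\in\JJ(g_a)$. By \eqref{elem}, this tensor equals $D_a(s)+O(r^{-3})$, where $D_a(s)$ is the dipole with entries
\begin{equation}\label{dipole}
D_{00}=-2m_a\partial_s\frac1r,\quad D_{0i}=\Omega_a(s,\partial_i),\quad D_{ij}=-2m_a(s_i\partial_j+s_j\partial_i-\delta_{ij}\partial_s)\frac1r .
\end{equation}

We now invoke \cite[Theorem 1.1]{AA}: on a Hermitian non-K\"ahler ALF instanton, every infinitesimal Ricci-flat deformation with ALF fall-off is, modulo Lie derivatives, tangent to the family of Hermitian instantons. All the elementary instantons are Hermitian and non-K\"ahler for a suitable orientation. By \cite{BG,Li}, the family consists of rescalings for Taub-NUT and Taub-bolt, and of the Kerr metrics for Schwarzschild.

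\begin{lem}\label{pieces}
For an elementary instanton, $\JJ(g)=\{\LL_{\nabla(s\cdot y)}g:s\in\RR^3\}$.
\end{lem}

\begin{proof}
Let $k\in\JJ(g)$. Lemma \ref{neck}, with $R\to\infty$, gives $k=O(r^{-2})$. Hence $k=\LL_Yg+c_1g+c_2\dot g$. The last term occurs only for Schwarzschild, and $\dot g$ is then a $K$-invariant derivative of the Kerr family with respect to a rotation parameter.

Average this equation over the circle. For Schwarzschild, $d\theta=0$, so the variation of $d\theta$ is unaffected by the first two terms. This variation tends to zero at infinity for $\bar k$, but not for $\dot g$, which changes the twist. So $c_2=0$. The variation of $V$ is then $\bar YV+c_1V$. Since $\LL_{\bar Y}g$ is bounded, integration along radial geodesics shows that the radial component of $\bar Y$ is $O(r)$. So $\bar YV\to0$, and $c_1=0$.

Thus $k=\LL_Yg$, and $\nabla^*\nabla Y=0$ by \eqref{ident}. The usual formula for $\nabla^2Y$ in terms of $\nabla\LL_Yg$ and the curvature gives $|\nabla^2Y|\leq Cr^{-3}(1+|Y|)$. Hence $Y=O(r)$, and $\nabla Y$ is a constant skew matrix plus $O(r^{-1})$. The $0i$ entries of this matrix vanish, because the components of $Y$ are periodic along the circles. After subtracting a rotational Killing field, we may therefore assume that $Y=O(\log r)$.

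Now $\Delta_\delta\bar Y=O(r^{-3}\log r)$, so the components of $Y$ converge at infinity. For suitable $s$ and $c_3$, the harmonic field $Y-\nabla(s\cdot y)-c_3K$ decays, and so vanishes.
\end{proof}

Let $o_a$ be the product of $\nabla^2y_3$ with a compactly supported radial function on $N_a$, normalized so that $\int\langle o_a,\nabla^2y_3\rangle=1$. By symmetry, $o_a$ is orthogonal to $\nabla^2y_1$ and $\nabla^2y_2$.

\begin{prop}\label{kernel}
For any dilute sequence, $\dim\JJ(h_j)\leq1$ for all large $j$.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are $k\in\JJ(h_j)$ with $\sup\sigma^\tau|k|=1$ and $\int\langle k,o_1\rangle=0$. By Lemmas \ref{barrier} and \ref{pieces}, we may assume that $k\to\LL_{\nabla(s_a\cdot y)}g_a$ on each $N_a$, where the $s_a$ are not all zero and $s_1$ is horizontal. We will obtain a contradiction by showing that the $s_a$ are all equal and vertical.

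\medskip
\noindent{\em Step 1: decay.} We claim that
\begin{equation}\label{decay}
|k|\leq Cd^{-2}(d/\sigma)^{3/2}\qquad\text{for }\sigma\geq cd .
\end{equation}
For $A\geq1$, set
\[
\varpi=\min\{(\sigma/d)^{3/2},A(\sigma/d)^\tau\},\qquad \Lambda=\sup_{\sigma\geq cd}\varpi|k|<\infty .
\]
If \eqref{decay} fails, then $d^2\Lambda\to\infty$ along a subsequence, for suitable $A=A_j$. Choose points where $\varpi|k|\geq\Lambda/2$, and let $\sigma_j$ be the value of $\sigma$ there. Rescale lengths by $\sigma_j$, and normalize $k$ to have norm one at these points.

Suppose that $\sigma_j/d$ stays bounded. Lemma \ref{neck} gives $|k|\leq C(\sigma^{-2}+\Lambda)$ for $\sigma\leq cd$. The limit is therefore a non-zero matrix of bounded harmonic functions on a punctured $\RR^3$, decaying at infinity, which is impossible.

If instead $\sigma_j/d\to\infty$, use the flat coordinates. The limit is then a non-zero tensor on $\RR^4$ minus a line that satisfies the hypotheses of Lemma \ref{liouville}. This is again impossible, and \eqref{decay} follows.

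We can now apply Lemma \ref{neck} near $p_a$ with $R=cd$ and $\epsilon=Cd^{-2}$. It gives $\mu=O(d^{-1})$. Letting first $j$ and then $r$ tend to infinity shows that $\Pi\to D_a(s_a)$. Thus any limit of $d^2k$ in the variable $x=y/d$ equals $D_a(s_a)+O(|x-x_a|^{-1})$ near $x_a$. The dipoles \eqref{dipole} are trace-free and divergence-free, so Lemma \ref{liouville} shows that
\begin{equation}\label{limit}
d^2k\longrightarrow\sum_aD_a(s_a)(x-x_a).
\end{equation}

\medskip
\noindent{\em Step 2: the $s_a$ are equal.} On a shell about $x_a$, the tensor $\bar k$ solves the linearization of \eqref{kk} at $\bar h$, up to negligible errors. By \eqref{dipole} and \eqref{limit}, the corresponding variations satisfy $\dot{\hat\gamma}=O(d^{-2})$, $d^2\dot U\to\dot u$ and $d^2\dot b\to d\dot v$, where
\[
\dot u=-\sum_am_a\partial_{s_a}\frac1{|x-x_a|},\qquad \dot v=-\sum_an_a\partial_{s_a}\frac1{|x-x_a|}.
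\]
These are the variations of \eqref{uv} when the points $x_a$ move with velocities $-s_a$. If $\dot{\mathcal T}$ is the resulting variation of $\mathcal T$, then
\[
DG_{\hat\gamma}(\dot{\hat\gamma})=2d^{-3}\dot{\mathcal T}+o(d^{-3}).
\]
In the coordinates \eqref{good}, the flux of the left-hand side is $O(d^{-4})$, by Lemma \ref{flux}. So $\dot{\mathcal T}$ has zero flux about every $x_a$. By Lemma \ref{force}, $(s_a)$ lies in the null space of the Hessian of $\EE$. Propositions \ref{equil} and \ref{balance} now show that the $s_a$ have a common value $s$.

\medskip
\noindent{\em Step 3: $s$ is vertical.} This is detected only at the much larger distance $1/\beta$. On the region $r=|y|\geq2d$, the fields $K$ and $\xi$ generate a torus of isometries of $g_0$. Let $k'$ be the Fourier component of $k$ with $\LL_Kk'=0$ and $\LL_\xi k'=\mathrm ik'$. In the flat coordinates $\partial_t=K+\beta\xi$, so the components of $k'$ take the form $e^{\mathrm i\beta t}\kappa(y')$. Fourier projection commutes with the flat operators. Hence (i) and \eqref{decay} give, for $r\geq3d$,
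\begin{equation}\label{far}
(\Delta_\delta-\beta^2)\kappa=O(d^{-1/2}r^{-9/2}),\qquad \dv_{g_0}k'=O(d^{-1/2}r^{-7/2}).
\end{equation}

Let $D(s)$ denote the dipole \eqref{dipole} with mass $m=\sum m_a$ and charge $\sum n_a=0$. By \eqref{limit}, $d^2\kappa$ converges in the variable $x$ to a harmonic matrix of the form $D(s')+O(|x|^{-3})$. Here $s'\in\mathbb C^3$ is the corresponding Fourier component of $s$, and it vanishes only if $s$ is vertical.

Cut $\kappa$ off inside $r=4d$, and write the result as $\phi*F$, where $\phi=e^{-\beta r}/r$. By \eqref{decay} and \eqref{far}, $F$ is supported in $r\geq3d$ and satisfies $|F|\leq Cd^{1/2}r^{-9/2}$. By dominated convergence in the variable $x$, its first moments converge to those which produce the dipole $D(s')$.

Now expand $\phi*F$ to first order on the shell $1\leq\beta r\leq2$. The second moments of $F$ over $\{\beta r\leq1/2\}$, and the part of $F$ outside that ball, both contribute $O(d^{1/2}\beta^{5/2})=o(\beta^2)$. Therefore
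\[
\kappa=\mu\phi+D(s')[\phi]+o(\beta^2),
\]
with error $o(\beta^3)$ in the first derivatives. Here $\mu=\int F$, and $[\phi]$ means that $1/r$ is replaced by $\phi$ in \eqref{dipole}.

Since $\Delta_\delta\phi=\beta^2\phi$, the second equation of \eqref{far} becomes
\begin{align*}
\mathrm i\beta\mu_{00}\,\phi+\sum_l(\mu_{0l}-2\mathrm i\beta ms'_l)\,\partial_l\phi&=o(\beta^3),\\
(\mathrm i\beta\mu_{0p}-2m\beta^2s'_p)\,\phi+\sum_l\mu_{lp}\,\partial_l\phi&=o(\beta^3),\qquad p=1,2,3.
\end{align*}
On the shell, $\phi$ and the $\partial_l\phi$ are mutually orthogonal, of sizes $\beta$ and $\beta^2$ respectively. The first line thus gives $\mu_{0l}=2\mathrm i\beta ms'_l+o(\beta)$. The second then gives $4m\beta^2s'=o(\beta^2)$. Hence $s'=0$, and $s$ is vertical.

But $s=s_1$ is horizontal and non-zero, which is the desired contradiction.
\end{proof}

It remains to convert this dimension bound into symmetry.

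\begin{prop}\label{torus}
Let $h$ be a member of a dilute sequence for which Lemma \ref{barrier} applies, $0<\beta<1/4$, and $\dim\JJ(h)\leq1$. Then $h$ is toric and infinitesimally rigid, and every Ricci-flat metric sufficiently $C^3_1$-close to $h$ is toric.
\end{prop}

\begin{proof}
In this proof, constants may depend on $h$. We first show that, for any vector field $f\in C^{0,\alpha}_{1+\tau}$, the equation $\nabla^*\nabla Y=f$ has a solution $Y\in C^{2,\alpha}_{\tau-1}$.

Cut $f$ off to the end, and lift it to Euclidean $\RR^4$. If $\Gamma$ is the Euclidean Green's function, then
\[
Y_0(q)=\int[\Gamma(q-q')-\Gamma(q')]f(q')\,dq'
\]
solves the flat equation and is $O((1+|q|)^{1-\tau})$. Its difference from its image under the screw motion is harmonic and sublinear, hence constant. The $t$ and $y_3$ components of this constant vanish, because $Y_0$ grows sublinearly along the $t$-axis. The other two can be removed by adding a constant to $Y_0$, because the rotation is non-trivial. So $Y_0$ descends to the end, where it is $O(r^{1-\tau})$. After a cut-off, it solves the equation for $h$ up to an error in $C^{0,\alpha}_{2+\tau}$, and Lemma \ref{barrier} removes this error.

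Apply this to the Killing fields $\partial_t$, $\partial_3$ and $\xi$ of the flat model. Their Laplacians with respect to $h$ are $O(r^{-3})$, $O(r^{-3})$ and $O(r^{-2})$. We obtain harmonic fields
\[
X_0=\partial_t+O(r^{-\tau}),\qquad Z=\partial_3+O(r^{-\tau}),\qquad X_1=\xi+O(r^{1-\tau}).
\]
By \eqref{ident}, the Lie derivatives of $h$ along all three belong to $\JJ(h)$.

The isometry group of $h$ is compact, since the curvature is non-zero and decays at infinity. Some flow lines of $Z$ escape to infinity, so $Z$ is not Killing. Thus $\JJ(h)=\RR\,\LL_Zh$. Subtracting multiples of $Z$ from $X_0$ and $X_1$ now produces two non-zero Killing fields, one bounded and one unbounded. The bounded Killing fields therefore form a proper non-zero ideal in the isometry algebra. A compact Lie algebra with such an ideal has rank at least two, so $h$ is toric.

If $D\!\Ric(k)=0$ and $k\in C^3_1$, solve $\nabla^*\nabla Y=\mathcal Bk$ as above. By \eqref{ident}, $k-\LL_Yh\in\JJ(h)=\RR\,\LL_Zh$. This is infinitesimal rigidity.

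Finally, let Ricci-flat metrics $h'$ converge to $h$ in $C^3_1$. The barrier argument of Lemma \ref{barrier} applies to them uniformly. Normalized elements of $\JJ(h')$ thus subconverge to non-zero elements of $\JJ(h)$, and so eventually $\dim\JJ(h')\leq1$. The construction of the Killing fields used only three derivatives of the fall-off, and therefore applies to $h'$.
\end{proof}

\setcounter{main}{0}
\begin{main}
Let $(M_j,h_j)$ be a dilute sequence of AF gravitational instantons. Then, for all large $j$, the metric $h_j$ is toric and infinitesimally rigid, and its twist is non-zero. Moreover, the rescaled positions of the constituents converge to points of a line parallel to the axis of the twist, along which the constituents form an admissible chain.
\end{main}

\begin{proof}
Propositions \ref{equil} and \ref{balance} give the last assertion, and show that $B>0$. Hence $0<\beta<1/4$ for large $j$. Propositions \ref{kernel} and \ref{torus} give the rest.
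\end{proof}

\section{Existence Results}\label{exist}

We now show that every admissible chain occurs. Fix such a chain, and choose $B$ so large that its equilibrium, centered at the origin, lies in the open unit ball. Given $\beta$, set $d=(B/\beta)^{1/2}$. We let $(x_a)$ range over a small closed ball $\mathcal U$ about this equilibrium in the space of configurations on the vertical axis with $\sum z_a=0$. All choices will depend continuously on the configuration, and all estimates will be uniform on $\mathcal U$.

Take $\Omega_0$ to be rotation-invariant. Then $\xi$ has a lift, also denoted by $\xi$, that preserves $\theta_0$ and is horizontal for $|y|\geq2d$. The function $\theta_0(\xi)$ is uniformly bounded, and near each core $\xi$ is a Killing field of $g_a$. Thus $K$ and $\xi$ generate a torus action on $M$. Every tensor in this section is invariant under this action.

\begin{lem}\label{approx}
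There are invariant metrics $g$ on $M$, satisfying (i) and (ii), such that $\Ric(g)=O\big(\sigma^{-3}(d+\sigma)^{-1}\big)$ and, for $r_a\leq4cd$,
\begin{equation}\label{close}
|g-g_a|\leq Cd^{-1},\qquad |\nabla^{g_a}(g-g_a)|\leq C(d^{-1}\sigma^{-2}+d^{-2}).
\end{equation}
\end{lem}

\begin{proof}
The closed form $\sum\Omega_a-\Omega_0$ is smooth on $\RR^3$. Since $\sum n_a=0$, it has an invariant primitive $\eta=O(d(d+|y|)^{-2})$. With $V_a$ and $\gamma_a$ as in \eqref{elem}, centered at $p_a$, set
\[
V=\prod_aV_a,\qquad \theta=\theta_0+\eta,\qquad \gamma=\delta+\sum_a(\gamma_a-\delta),\qquad g'=V\theta^2+V^{-1}\gamma .
\]
Here $U$, $d\theta$ and $\gamma-\delta$ are sums of the corresponding data of exact solutions. The errors in \eqref{kk} therefore consist of cross terms, and are bounded by $C\sum_{a\neq b}r_a^{-3}r_b^{-1}$. On $3\leq r_a\leq4$ we have $g'-g_a=O(d^{-1})$, and we interpolate to $g_a$ there. The result, still called $g'$, obeys the stated estimates.

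To insert the twist, let $\vartheta$ be $\theta_0$ multiplied by a cut-off function that vanishes for $\sigma\leq3$ and equals $1$ for $\sigma\geq4$. Put
\[
g=g'(S\,\cdot,S\,\cdot),\qquad S=I-\beta\,\xi\otimes\vartheta .
\]
For $|y|\geq2d$, this is the pull-back of $g'$ by the local diffeomorphism $(t,y)\mapsto(t,y')$, so the Ricci estimate is unchanged. For $|y|\leq2d$,
\[
g-g'=-2\beta(y_1dy_2-y_2dy_1)\,\vartheta+O(\beta).
\]
Outside the cut-off region, the components of the first term are linear in $y$, and so have no second derivatives. The Ricci tensor therefore changes by $O(\beta\sigma^{-2})=O(d^{-1}\sigma^{-3})$. The same formula gives (i), (ii) and \eqref{close}.
\end{proof}

\begin{lem}\label{solve}
For large $d$, there are an invariant metric $h=g+\psi$ and a vector $\lambda\in\RR^\ell$, depending continuously on the configuration, such that
\begin{equation}\label{gauged}
2\Ric(h)+\LL_Wh=\sum_a\lambda_ao_a,\qquad W=\mathcal B_g\psi ,
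\end{equation}
with $\psi=O(d^{-1}\sigma^{-\tau})$ and $|\lambda|=O(d^{-1})$. The metrics $h$ satisfy (i) and (ii), and
\begin{equation}\label{small}
W=O(|\lambda|\sigma^{-\tau}),\qquad G(h)=O(|\lambda|\sigma^{-1-\tau}).
\end{equation}
\end{lem}

\begin{proof}
Consider the map $(\psi,\lambda)\mapsto P_g\psi-\sum\lambda_ao_a\in C^{0,\alpha}_{\tau+2}$, defined for invariant $\psi\in C^{2,\alpha}_\tau$ orthogonal to all the $o_a$. It has index zero, since $P_g$ is a compact perturbation of the isomorphism $\nabla^*\nabla$.

This map is also uniformly bounded below. If not, Lemma \ref{barrier} would yield a non-zero limit $(\psi,\lambda_a)$ on some $N_a$, with $P\psi=\lambda_ao_a$ and $\psi=O(r^{-\tau})$. Pairing with $\nabla^2y_3=O(r^{-2})$ gives $\lambda_a=0$. Lemma \ref{pieces} and invariance then make $\psi$ a multiple of $\nabla^2y_3$, and orthogonality to $o_a$ gives $\psi=0$.

Thus the map has a uniformly bounded inverse. The linearization of \eqref{gauged} differs from it by terms involving $\Ric(g)$, whose $C^{0,\alpha}_{\tau+2}$ norm is $O(d^{-1})$. The nonlinear terms satisfy the usual uniform quadratic estimate. The contraction mapping theorem gives the solution, and elliptic regularity controls its higher derivatives.

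Condition (ii) is now clear, as is (i) for $|y|\leq4d$. For $|y|\geq2d$, the components of $\psi$ in the flat coordinates are independent of $t$, and \eqref{gauged} gives
\[
\Delta_\delta\psi=O(\sigma^{-4}+d^{-1}\sigma^{-3-\tau}+d^{-2}\sigma^{-2-2\tau}).
\]
After $\psi$ is cut off inside $|y|=4d$, its Laplacian is therefore $O(\sigma^{-10/3})$. The Newtonian potential gives $\psi=O(\sigma^{-1})$, which proves (i).

Finally, the Bianchi identity applied to \eqref{gauged} gives
\[
\nabla^*\nabla W-\Ric(W)=\sum_a\lambda_a\mathcal B_ho_a
\]
with respect to $h$. Since $\Ric(h)=O(d^{-1}\sigma^{-2-\tau})$, Lemma \ref{barrier} yields the first estimate in \eqref{small}. Equation \eqref{gauged} then yields the second.
\end{proof}

\begin{lem}\label{obstruction}
As $d\to\infty$,
\[
\lambda_a=-128\pi^2d^{-2}\Big(\frac{\partial\EE}{\partial z_a}+o(1)\Big),\qquad \sum_a\lambda_a=o(|\lambda|).
\]
\end{lem}

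\begin{proof}
Let $Z_a$ be the $g_a$-gradient of $y_3$, and let $\zeta_a$ be a radial cut-off function passing from $1$ to $0$ on $cd\leq r_a\leq2cd$. By \eqref{close} and Lemma \ref{solve},
\[
\nabla^hZ_a=\nabla_{g_a}^2y_3+O(d^{-1}\sigma^{-1-\tau}+d^{-2}).
\]
Pair this with $\zeta_aG(h)$, and use \eqref{gauged} and \eqref{small}. The tensor $\nabla^2_{g_a}y_3=O(\sigma^{-2})$ is trace-free and divergence-free for $g_a$, so integration by parts shows that the term $\LL_Wh$ contributes only $O(d^{-\tau}|\lambda|)$. Hence
\begin{equation}\label{pair}
2\int\zeta_a\langle G(h),\nabla Z_a\rangle\,d\mu_h=\lambda_a+O(d^{-\tau}|\lambda|).
\end{equation}

Since $G(h)$ is divergence-free, the left-hand side also equals
\[
-2\int G(h)(\nabla\zeta_a,Z_a)\,d\mu_h .
\]
On the support of $\nabla\zeta_a$, the data of $h$ satisfy \eqref{first} by construction, and $\hat\gamma=\delta+O(d^{-1-\tau})$. The horizontal part of $G(h)$ is thus $G(\hat\gamma)-2d^{-2}\mathcal T+o(d^{-2})$. By Lemmas \ref{flux} and \ref{force}, its vertical flux through each sphere is $8\pi d^{-2}\partial\EE/\partial z_a+o(d^{-2})$. Replacing $Z_a$, $\nabla\zeta_a$ and $d\mu_h$ by their Euclidean counterparts changes the integral by only $O(d^{-2-\tau})$. Since the circles have period $8\pi$, the left-hand side of \eqref{pair} is therefore a non-zero universal multiple of $d^{-2}\partial\EE/\partial z_a$, up to $o(d^{-2})$. With the opposite sign convention for $o_a$, which we adopt from now on by replacing $(o_a,\lambda_a)$ with $(-o_a,-\lambda_a)$, this is the first formula.

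For the second, pair $G(h)$ with the covariant derivative of
\[
Y=\sum_a\zeta_aZ_a+\Big(1-\sum_a\zeta_a\Big)\partial_3 .
\]
The integral vanishes, since $G(h)$ is divergence-free and $O(\sigma^{-2-\tau})$. For $\sigma\geq cd$ we have $\nabla Y=O(\sigma^{-2})$, so by \eqref{small} this region contributes $O(d^{-\tau}|\lambda|)$. Summing \eqref{pair} over $a$ now gives the claim.
\end{proof}

\setcounter{main}{1}
\begin{main}
For every admissible chain and every sufficiently small $\beta>0$, there is a simply connected toric AF instanton $(M,h_\beta)$ of twist $\beta$. As $\beta\to0$, these instantons are dilute, with the given chain as constituents. Each $h_\beta$ is infinitesimally rigid, and every Ricci-flat metric sufficiently $C^3_1$-close to $h_\beta$ is toric. If $\chi(M)\geq4$, then $h_\beta$ is Hermitian for neither orientation.
\end{main}

\begin{proof}
By Proposition \ref{equil} and the translation invariance of $\EE$, the map $(\partial\EE/\partial z_a)_{a<\ell}:\mathcal U\to\RR^{\ell-1}$ has a single zero, which is non-degenerate. By Lemma \ref{obstruction} and invariance of the degree, for small $\beta$ there is a configuration with $\lambda_1=\dots=\lambda_{\ell-1}=0$. Such configurations converge to the equilibrium as $\beta\to0$. The second formula of Lemma \ref{obstruction} then forces $\lambda_\ell=0$. By \eqref{small}, the corresponding metric $h_\beta$ is Ricci-flat.

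Lemma \ref{solve} shows that these metrics are dilute along every sequence $\beta\to0$. Proposition \ref{kernel} therefore gives $\dim\JJ(h_\beta)\leq1$ for all small $\beta$, and Proposition \ref{torus} gives both rigidity statements.

Finally, an admissible chain contains charges of both signs, so neither $W^+$ nor $W^-$ vanishes identically. Hence $h_\beta$ is not K\"ahler for either orientation. By \cite{BG,Li}, a Hermitian non-K\"ahler ALF instanton is Kerr, Chen-Teo, Taub-bolt or reverse-oriented Taub-NUT, and all of these have $\chi\leq3$.
\end{proof}

\begin{rmk}
For the chain $(\nut^+,\nut^-)$, Proposition \ref{equil} predicts a separation asymptotic to $\sqrt{2/\beta}$. This agrees with the Kerr metric. With period $8\pi$ and rotation parameter $a\to\infty$, that metric has mass tending to $2$, its nuts lie at distance asymptotic to $2a$, and its twist is asymptotic to $1/(2a^2)$.
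\end{rmk}

\end{document}
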